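\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{thm}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Av}{\operatorname{av}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Planar monomials in all but finitely many characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $p_0$ such that, for every prime $p\ge p_0$ and every $n\ge 1$, each planar monomial over $\F_{p^n}$ has exponent of the form $p^a+p^b$. This settles the monomial case of the Dembowski--Ostrom conjecture outside a finite set of characteristics, with no condition on the degree of the field.
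\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Section 1 recalls that planarity of $x^d$ over $\F_{p^n}$ forces an inequality between digit sums, and restates that inequality in terms of a lattice in $\R^{2n}$. Section 2 uses the geometry of numbers and linear programming duality to show that, for large $p$, a bounded multiple of $d$ is a signed sum of boundedly many powers of $p$. Section 3 turns such a sum into an element of a group ring satisfying a real analogue of the digit inequality. Section 4 classifies these elements and concludes that $d\equiv p^a+p^b \pmod{p^n-1}$ as soon as $p$ exceeds a constant \textbf{independent of $n$}. We do not compute the constant, and the characteristics below it remain open.

\section{The setting, and some preliminary results}
Let $p$ be an odd prime, let $n,d\ge1$ be integers, and put $q:=p^n$, $N:=q-1$. The monomial $x^d$ is \emph{planar} over $\F_q$ if $x\mapsto (x+h)^d-x^d$ permutes $\F_q$ for each $h\in\F_q^\times$.

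For real $t$, write $\{t\}\in[0,1)$ and $\{t\}_+\in(0,1]$ for its representatives modulo $1$. For $x\in\Z$, let $s(x)$ be the sum of the base $p$ digits of the least nonnegative residue of $x$ modulo $N$. Thus $s(x)=(p-1)\sum_{i=0}^{n-1}\{p^ix/N\}$. We define
$$V(d):=\min_{x\not\equiv0 \bmod N}\frac{s(x)+s(-dx)}{n(p-1)}.$$
Choose a nontrivial additive character $\psi$ of $\F_q$, and put
$$S(a,b):=\sum_{x\in\F_q}\psi(bx^d+ax).$$
We view these sums in $\overline{\Q}_p$, with the valuation normalized by $\ord_q(q)=1$.

The first two lemmas are known. The Mellin transform argument is standard, cf.\ \cite{La-Ve} and \cite[proof of Thm.~2.7]{K-RL-T}. Its consequence for planar monomials is due to Beierle and Beyne \cite[Cor.~1.3]{Be-Be}.

\begin{lem}\label{mellin}
There exist $a,b\in\F_q^\times$ with $\ord_q S(a,b)\le V(d)$.
\end{lem}
\begin{proof}
Let $\omega$ be the Teichm\"uller character, and $g(u):=\sum_{t\ne0}\psi(t)\omega^{-u}(t)$. Stickelberger's theorem says that $\ord_q g(u)=s(u)/(n(p-1))$. For $u\not\equiv0 \bmod N$ and $v:=-du$, interchanging the summations gives
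$$\sum_{a,b\in\F_q^\times}S(a,b)\,\omega^{-u}(b)\,\omega^{-v}(a)=(q-1)g(u)g(v).$$
Take for $u$ an integer at which the minimum defining $V(d)$ is attained.
\end{proof}

\begin{lem}\label{planar}
If $x^d$ is planar over $\F_q$, then
$$d\equiv2 \bmod (p-1),\qquad \gcd(d,N)=2,\qquad V(d)\ge1/2.$$
\end{lem}
\begin{proof}
The monomial is also planar over $\F_p$, so the congruence holds by Johnson's theorem \cite{Jo}. In particular $d$ is even. Each $\zeta\ne1$ in $\F_q$ with $\zeta^d=1$ gives a zero $1/(\zeta-1)$ of $(x+1)^d-x^d$. There is only one zero, so $\gcd(d,N)=2$.

For $b\ne0$, planarity gives $S(a,b)\overline{S(a,b)}=q$. As $\Q(\zeta_p)$ has a single prime over $p$, we get $\ord_qS(a,b)=1/2$. Now apply Lemma \ref{mellin}.
\end{proof}

Here is some notation for a finite abelian group $G$. For $X\in\R^G$, we write $\Sigma X$ for the sum of its coordinates, $\Av X$ for their average, and $\|X\|:=\Av|X|$. Functions, products and inequalities are taken coordinatewise. A real number also denotes the corresponding constant vector, and $\delta_i$ is the $i$-th standard basis vector. An element $\theta=\sum_g\theta_g[g]$ of $\Q[G]$ acts on $\R^G$ by
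$$(\theta X)_i:=\sum_g\theta_gX_{i+g}.$$
Every row and every column of this matrix is a rearrangement of the coefficients of $\theta$. We put $|\theta|:=\sum_g|\theta_g|$.

Until Section 4, we take $G:=\Z/n\Z$. For $u$ in $\Z^G$ or in $\Z[G]$, the residue $u(p):=\sum_iu_ip^i \bmod N$ is well defined. Let $L\subset\R^G\times\R^G$ be the lattice of all $(X,Y)$ for which there is an integer $x$ with
$$X_i\equiv p^ix/N,\qquad Y_i\equiv p^idx/N\pmod 1\qquad(i\in G).$$
Its dual for the standard scalar product is
$$L^*=\{(a,b)\in\Z^G\times\Z^G:\ a(p)+d\,b(p)\equiv0 \bmod N\}.$$
Distances, written $\dist$, refer to the norm $\|X\|+\|Y\|$.

For $0<\tau<1$, put $f_\tau(t):=\{t\}$ if $\{t\}\ge\tau$, and $f_\tau(t):=1$ otherwise. This function has period $1$, is at most $1$, and satisfies $f_\tau(t)\le t$ for all $t\ge\tau$. Define
$$\Phi_\tau(X,Y):=\Av f_\tau(X)+\Av f_\tau(-Y).$$

\begin{lem}\label{robust}
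For all $(X,Y)\in\R^G\times\R^G$, we have
$$\Phi_\tau(X,Y)\ge V(d)-\tau^{-1}\dist((X,Y),L).$$
\end{lem}
\begin{proof}
Every $(X',Y')\in L$ satisfies $\Av\{X'\}_++\Av\{-Y'\}_+\ge V(d)$. This is the definition of $V(d)$ when $x\not\equiv0$, and the left side is $2$ when $x\equiv0$. So it is enough to check that
$$\{t'\}_+\le f_\tau(t)+|t-t'|/\tau$$
for real $t,t'$. We may assume $\tau\le t<1$. If $t'>0$, use $\{t'\}_+\le t'$. If $t'\le0$, the right side is at least $1$.
\end{proof}

To apply this lemma we need a supply of points close to $L$, with errors that do not grow with $n$. A Euclidean lattice is \emph{stable} if it has covolume $1$ and each nonzero sublattice has covolume at least $1$ in its span. The dual of a stable lattice is stable. We use the following deep result.

\begin{thm}[\cite{R-SD}, \cite{Kl-Le}]\label{cover}
There is an absolute constant $C$ such that every stable lattice of rank $m$ has Euclidean covering radius at most $C\sqrt m$.
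\end{thm}

Indeed, Regev and Stephens-Davidowitz \cite[\S6]{R-SD} bound this radius by $2\sqrt m$ times the supremum of the isotropic constants of symmetric convex bodies of dimension at most $m$. Klartag and Lehec \cite{Kl-Le}, in solving Bourgain's slicing problem, prove that this supremum is bounded independently of $m$.

\begin{lem}\label{subspace}
Let $M\subset\R^m$ be a lattice of full rank, and let $r>0$. There is a linear subspace $E$ such that, in the Euclidean norm, each point of $E$ is within $Cr\sqrt m$ of $M$, and each point of $E^\perp$ is within $Cr^{-1}\sqrt m$ of $M^*$.
\end{lem}
\begin{proof}
Take the canonical filtration $0=M_0\subset\dots\subset M_l=M$, cf.\ \cite{Gr}. The $M_i$ are primitive, and $M_i/M_{i-1}$, with the metric given by orthogonal projection, is $r_i$ times a stable lattice, where $r_1<\dots<r_l$. Let $j$ be the number of $i$ with $r_i\le r$, and let $E$ be the span of $M_j$.

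The square of the covering radius of a filtered lattice is at most the sum of the squares of those of its successive quotients. [Approximate first in the top quotient, then in the next one, and so on.] By Theorem \ref{cover}, $M_j$ therefore has covering radius at most $Cr\sqrt m$ in $E$.

The lattice $M^*\cap E^\perp$ is dual to $M/M_j$. It has a filtration whose quotients are $r_i^{-1}$ times stable lattices, for $i>j$. The same argument applies to it.
\end{proof}

For $i\in G$, let $\bar\imath\in\{0,\dots,n-1\}$ be its representative. Define operators $W$ and $\rho$ on $\R^G$ by
$$(Wu)_i:=\frac1N\sum_{j\in G}p^{\overline{i+j}}u_j,\qquad(\rho u)_i:=u_{-1-i}.$$
If $u$ is integral, then $(Wu)_i\equiv p^iu(p)/N \bmod 1$. The matrix $(p-1)W$ is a convex combination of permutation matrices, in which the involution $\rho$ has weight $(p-1)p^{n-1}/N\ge1-1/p$. Hence
$$\|Wu\|\le\frac{\|u\|}{p-1},\qquad\|(p-1)Wu-\rho u\|\le\frac{2\|u\|}{p}.$$

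\begin{lem}\label{supply}
Suppose $d\equiv2\bmod(p-1)$. The following hold, with absolute implied constants.
\begin{enumerate}[\rm(i)]
\item For real $t$, the point $(t,2t)$ is at distance $O(1/p)$ from $L$.
\item There is a subspace $E\subset\R^G\times\R^G$, all of whose points are at distance $O(p^{-1/2})$ from $L$, such that for every $(A,B)\in E^\perp$,
$$\dist\bigl((-\rho B,\rho A),L\bigr)=O\bigl(p^{-1/2}+(\|A\|+\|B\|)/p\bigr).$$
\item Let $k\ge1$ and $\alpha\in\Z[G]$ satisfy $\alpha(p)\equiv kd\bmod N$, and put $\theta:=\alpha/k$. For every $X\in\R^G$,
$$\dist\bigl((X,\theta X),L\bigr)=O\bigl((k+|\alpha|)(1+\|X\|)/p\bigr).$$
\end{enumerate}
\end{lem}
\begin{proof}
(i) Taking $x=jN/(p-1)$ shows that $(t,2t)\in L$ for $t=j/(p-1)$.

(ii) Apply Lemma \ref{subspace} to $L$, with $r=p^{-1/2}$. By Cauchy--Schwarz, the points of $E$ are at distance at most $2Cp^{-1/2}$ from $L$. Likewise $(p-1)(A,B)$ is at distance at most $2Cp^{1/2}$ from some $(a,b)\in L^*$.

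The integer $x=-b(p)$ satisfies $dx\equiv a(p)$, so $(-Wb,Wa)\in L$. This point is at distance at most $2Cp^{1/2}/(p-1)$ from $(p-1)(-WB,WA)$. The latter is at distance at most $2(\|A\|+\|B\|)/p$ from $(-\rho B,\rho A)$.

(iii) For integral $u$, taking $x=ku(p)$ shows that $(kWu,\alpha Wu)\in L$. Obtain $u$ by rounding the coordinates of $(p-1)\rho X/k$. Then $\|Wu-X/k\|\le(1+2\|X\|)/(p-1)$.
\end{proof}

\section{A criterion for sparse exponents}
A \emph{critical sequence} is a sequence of triples $(p,n,d)$ with
$$p\to\infty,\quad d\equiv2\bmod(p-1),\quad\gcd(d,N)=2,\quad\liminf V(d)\ge1/2.$$
Nothing is assumed about $n$. Limits will be taken along such a sequence, whose index we suppress.

A point $(X,Y)$, chosen for each term, is \emph{near $L$} if its distance to $L$ tends to $0$. Sums and negatives of such points are again near $L$. By Lemma \ref{robust}, for every fixed $\tau$,
$$(X,Y)\text{ near }L\quad\Longrightarrow\quad\liminf\Phi_\tau(X,Y)\ge1/2.\eqno(*)$$

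For $y\in\Z$, define its \emph{weight} by
$$\wt(y):=\min\{|\alpha|:\alpha\in\Z[G],\ \alpha(p)\equiv y\bmod N\}.$$

\begin{lem}\label{vertical}
Suppose that, along a critical sequence, $\wt(kd)\to\infty$ for each fixed $k\ge1$. Fix $\epsilon_1,\epsilon_2\in(0,1/2)$. After discarding finitely many terms, there are vectors $Z\in\R^G$ such that $(0,Z)$ is near $L$, and such that $\gamma:=\{-Z\}$ satisfies
$$\Av\gamma\le1/2,\qquad\#\{i:\gamma_i<\epsilon_j\}\le5\epsilon_jn\quad(j=1,2).$$
\end{lem}
\begin{proof}
By a diagonal argument, choose for each term a real $m>0$ so that $m/p\to0$, while $(m/p)^2\wt(kd)\to\infty$ for each fixed $k$. Let the coordinates of $u\in\Z^G$ be independent geometric random variables on $\{0,1,2,\dots\}$ with mean $m$. Put $Z_i:=p^{\bar\imath}d\,u(p)/N \bmod 1$. Then $(Wu,Z)\in L$, and the expected value of $\|Wu\|$ is $m/(p-1)\to0$.

The law of $Z_i$ modulo $1$ does not depend on $i$. We claim that it tends to the uniform law. Fix $k\ge1$, and let $y_j\in(-1/2,1/2]$ represent $p^jkd/N$ modulo $1$. The numbers $a_j:=py_j-y_{j+1}$ are integers, and
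$$\sum_{j=0}^{n-1}a_jp^{n-1-j}=Ny_0\equiv kd\bmod N.$$
Consequently
$$\wt(kd)\le\sum_j|a_j|\le\sum_ja_j^2\le(p+1)^2\sum_jy_j^2.$$
The $k$-th Fourier coefficient of the law of $Z_0$ has squared modulus
$$\prod_j\bigl(1+4m(m+1)\sin^2\pi y_j\bigr)^{-1}\le\Bigl(1+16m^2\sum_jy_j^2\Bigr)^{-1}.$$
This tends to $0$, which proves the claim.

The proportion of $i$ with $Z_i$ within $\epsilon_j$ of an integer thus has expected value $2\epsilon_j+o(1)$. By Markov's inequality, it exceeds $5\epsilon_j$ with probability at most $2/5+o(1)$. Also $\|Wu\|$ exceeds $(m/p)^{1/2}$ with probability $o(1)$. Choose an outcome avoiding these three events. Finally, since $\{Z\}+\{-Z\}\le1$, we can arrange $\Av\gamma\le1/2$ by changing the sign of $Z$ if necessary.
\end{proof}

\begin{thm}\label{sparse}
For every critical sequence, there is an integer $k\ge1$ such that $\wt(kd)$ is bounded along a subsequence.
\end{thm}
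\begin{proof}
We first describe the plan. Starting at $(0,Z)$, where $\Phi_\tau$ is roughly $1/2$, we try to lower $\Phi_\tau$ by moving along $E$. This is a linear program. If it yields too little, its dual solution lies in $E^\perp$, and Lemma \ref{supply}(ii) converts that solution into another point violating $(*)$.

Suppose the theorem is false. Put $c:=10^{-4}$ and $\eta:=c/200$. Take $Z$ and $\gamma$ from Lemma \ref{vertical}, with $\epsilon_1=6\eta$ and $\epsilon_2=1/100$, and take $E$ from Lemma \ref{supply}(ii). Let
$$\lambda:=\max\{\Av(v-u):\ (u,v)\in E,\ u\ge-\eta,\ v\le\gamma+\eta\}.$$
The program is feasible and bounded. By duality, there are $A,B\ge0$ in $\R^G$ with
\begin{equation}\label{dual}
(A-1,\,1-B)\in E^\perp,\qquad\lambda=\eta\Av A+\Av\bigl(B(\gamma+\eta)\bigr).
\end{equation}
After passing to a subsequence, one of the following cases holds for all terms.

\smallskip
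{\it Case 1}: $\lambda\ge c$.

Let $(u,v)$ be optimal, and put
$$X:=u/2+\eta,\qquad Y:=Z+v/2+2\eta.$$
This is the sum of $(0,Z)$, a point of $E$, and $(\eta,2\eta)$, so it is near $L$. We have $X\ge\eta/2$. Modulo $1$, the vector $-Y$ equals
$$U:=\gamma-v/2-2\eta\ \ge\ \gamma/2-5\eta/2.$$
Take $\tau:=\eta/2$. Then $f_\tau(X)\le X$, and $f_\tau(U_i)\le U_i$ whenever $\gamma_i\ge6\eta$. At the remaining indices, at most $30\eta n$ in number, we use $f_\tau(U_i)\le U_i+2$. Thus
$$\Phi_\tau(X,Y)\le\Av\gamma-\lambda/2-\eta+60\eta\le1/2-c/5,$$
contrary to $(*)$.

\smallskip
{\it Case 2}: $\lambda<c$.

By \eqref{dual}, $\Av A\le200$, $\Av B\le200$, and $\Av(B\gamma)\le c$. If $B_i>1/8$, then $\gamma_i<1/100$ or $B_i\gamma_i>1/800$. So the proportion of such $i$ is at most $0.05+800c=0.13$.

Put $t:=10^{-3}$. Applying Lemma \ref{supply}(ii) to $-t(A-1,1-B)$ shows that $\bigl(t\rho(1-B),\,t\rho(1-A)\bigr)$ is near $L$. Adding $(-3t/4,-3t/2)$, we find that
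$$X:=t\rho(1/4-B),\qquad Y:=-t\rho(A+1/2)$$
is a point near $L$. Now $-Y\ge t/2$, and $t/8\le X_i\le t/4$ outside a proportion $0.13$ of the indices. For $\tau:=t/8$ this gives
$$\Phi_\tau(X,Y)\le0.13+t/4+200.5\,t<0.34,$$
again contrary to $(*)$.
\end{proof}

\section{Passage to the group ring}
Let $G$ be any finite abelian group. We call $\theta\in\Q[G]$ \emph{admissible} if it is invertible, its coefficients add up to $2$, and
$$\Av\{X\}+\Av\{-\theta X\}\ge1/2\eqno(**)$$
for every $X\in\R^G$ such that neither $X$ nor $\theta X$ has an integer coordinate.

The prime $p$ does not appear in this definition. To obtain $(**)$ for one term of a critical sequence, we copy a hypothetical counterexample into the later terms, where $p$ is much larger. The copying is a random form of the familiar tiling by F\o lner sets, cf.\ \cite{Or-We}.

\begin{thm}\label{transfer}
Every critical sequence has a subsequence with the following property. There is a fixed $k\ge1$, and for each term an element $\alpha\in\Z[\Z/n\Z]$, such that $\alpha(p)\equiv kd\bmod N$ and $\theta:=\alpha/k$ is admissible.
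\end{thm}
\begin{proof}
Write $G=\Z/n\Z$. By Theorem \ref{sparse}, we may assume that $\alpha(p)\equiv kd$, with $k$ fixed and $|\alpha|$ bounded.

The sum of the coefficients of $\alpha$ is bounded and congruent to $2k$ modulo $p-1$. So it equals $2k$ for large $p$. If a character of $G$ of order $m$ killed $\alpha$, then the value at $p$ of the $m$-th cyclotomic polynomial would divide both $\alpha(p)$ and $N$. It would therefore divide $\gcd(kd,N)$, which divides $2k$. That value is at least $p-1$, so $\alpha$ is invertible in $\Q[G]$ for large $p$. We discard the terms for which $p$ is too small. It remains to prove $(**)$.

Passing to a subsequence, write $\alpha=\sum_{j=1}^ra_j[g_j]$, where $r$ and the $a_j$ are fixed and only the $g_j\in G$ vary. Let $\varphi:\Z^r\to G$ send the basis vector $e_j$ to $g_j$. By a diagonal argument, we may assume that each vector of $\Z^r$ is either eventually in $\ker\varphi$ or eventually outside it.

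The vectors of the first kind form a subgroup $R$, which is finitely generated. After discarding finitely many terms, $\varphi$ always factors through $\Gamma:=\Z^r/R$. On any fixed finite subset of $\Gamma$, the map $\varphi$ is eventually injective.

Now fix one term, and denote its data by $G',\varphi',g_j',\theta'$. Suppose $(**)$ fails for $\theta'$ at a vector $X'\in\R^{G'}$. Then there are $\tau,\sigma>0$ with
$$\Phi_\tau(X',\theta'X')\le1/2-2\sigma.$$
Since $\Gamma$ is a finitely generated abelian group, it contains a nonempty finite set $F$ with
$$|F\cap(F-e_j)|\ge(1-\sigma/r)\,|F\cup(F-e_j)|\qquad(1\le j\le r).$$

Consider a term late enough that $\varphi$ is injective on each $F\cup(F-e_j)$. Order $G$ uniformly at random. Independently, attach to the elements $x\in G$ independent uniform labels $h_x\in G'$. For $i\in G$, let $b(i)$ be the element $b\in F$ for which $i-\varphi(b)$ comes first in the order, and put
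$$\pi(i):=h_{i-\varphi(b(i))}+\varphi'(b(i))\in G'.$$
Each $\pi(i)$ is uniformly distributed on $G'$.

With probability at least $1-\sigma/r$, the first element of $i-\varphi(F\cup(F-e_j))$ belongs to $i-\varphi(F\cap(F-e_j))$. When this happens, $b(i+g_j)=b(i)+e_j$, and so $\pi(i+g_j)=\pi(i)+g_j'$.

Put $X:=X'\circ\pi$. For each $i$, we have $(\theta X)_i=(\theta'X')_{\pi(i)}$ with probability at least $1-\sigma$. As $0\le f_\tau\le1$, the expected value of $\Phi_\tau(X,\theta X)$ is at most $1/2-\sigma$. For each late term, choose an outcome satisfying this bound. The vectors $X$ are uniformly bounded, so $(X,\theta X)$ is near $L$ by Lemma \ref{supply}(iii). This contradicts $(*)$.
\end{proof}

\section{Determination of the planar monomials}
Dembowski and Ostrom \cite{De-Os} raised the question whether every planar polynomial is, up to additive and constant terms, a linear combination of monomials $x^{p^a+p^b}$. Coulter and Matthews \cite{Co-Ma} gave counterexamples for $p=3$. They also showed that $x^{p^a+p^b}$ is planar over $\F_{p^n}$ exactly when $n/\gcd(n,a-b)$ is odd. For $p\ge5$, these are conjectured to be the only planar monomials, cf.\ \cite[Conj.~1.1]{Be-Be}.

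This conjecture is known for $n=1$ \cite{Jo}, $n=2$ \cite{Co}, $n=3$ \cite{B-C-V} and $n=4$ \cite{Co-La}. Beierle and Beyne \cite{Be-Be} proved it when $n$ is a power of $2$ and $p>5$, and they proposed attacking the general case through the inequality $V(d)\ge1/2$. Zieve \cite{Zi} proved it for exponents with $(d-1)^4\le q$, and it has been checked by computer for $q\le2^{30}$ \cite{Be-Fe}. None of these results covers all fields of any one characteristic.

We begin by classifying the admissible elements. In the next two statements, $G$ is a finite abelian group of order $n$, and $\theta^T$ is the transposed matrix.

\begin{lem}\label{boundary}
Let $\theta\in\Z[G]$ be admissible. Suppose $X,U\ge0$ are vectors in $\R^G$ such that $m:=\theta X+U$ is integral and $\Sigma X+\Sigma U<n/2$. Then there is a nonzero $\beta\in\R^G$ with
$$\beta\ge0,\qquad\theta^T\beta\ge0,\qquad\beta\cdot m=0.$$
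\end{lem}
\begin{proof}
Let $\mathcal C:=\{\theta X'+U':X',U'\ge0\}$. If $m$ is on the boundary of this cone, a supporting hyperplane provides $\beta$.

Suppose instead that $m$ is interior. Then $m-\epsilon(\theta1+1)\in\mathcal C$ for small $\epsilon>0$, so $m=\theta X'+U'$ with $X',U'$ strictly positive. Mixing in a small amount of this representation, we may assume that $X,U$ are strictly positive, still with $\Sigma X+\Sigma U<n/2$. After a small perturbation of $X$, and the corresponding change in $U=m-\theta X$, neither $X$ nor $\theta X$ has an integer coordinate. But $\{X\}\le X$ and $\{-\theta X\}=\{U\}\le U$, which contradicts $(**)$.
\end{proof}

\begin{thm}\label{classify}
Every admissible $\theta\in\Q[G]$ is of the form $[g]+[g']$, with $g,g'\in G$ not necessarily distinct.
\end{thm}
\begin{proof}
{\it Step 1}: $\theta$ has integer coefficients.

Let $k$ be their least common denominator, and suppose $k\ge2$. The vectors $\theta z$, $z\in\Z^G$, form a finite group modulo $\Z^G$, on which each coordinate is uniformly distributed in $k^{-1}\Z/\Z$. So the mean of $\Av\{-\theta z\}_+$ over this group is $1/2+1/(2k)$. At $z=0$ the value is $1$, which is larger. Hence some $z$ has $\Av\{-\theta z\}_+<1/2+1/(2k)$.

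For $0<t<1/(2k)$ and $X:=z+t$, we have $\{X\}=t$ and $\{-\theta X\}=\{-\theta z\}_+-2t$. This violates $(**)$ when $t$ is close to $1/(2k)$.

\smallskip
It now suffices to show that $\theta$ has no negative coefficient. We use induction on $n$, the case $n=1$ being clear. Suppose that $\theta$ has a negative coefficient, so that \textbf{every row of $\theta$ has a negative entry}. Put
$$\kappa:=\theta^{-1}\delta_0,\qquad a:=\max_i|\kappa_i|,\qquad P^\pm:=\{i:\kappa_i=\pm a\}.$$
Note that $\Sigma\kappa=1/2$.

\smallskip
{\it Step 2}: $a>1/2$.

Otherwise $X:=1/2-\kappa$ is nonnegative, with $\theta X=1-\delta_0$ and $\Sigma X=(n-1)/2$. Apply Lemma \ref{boundary} with $U=0$. The resulting $\beta$ is supported at $0$, so row $0$ of $\theta$ is nonnegative, a contradiction.

\smallskip
{\it Step 3}: $|P^+|=|P^-|$.

Let $t$ be a real number, not an integer, such that no $t\kappa_i$ lies in $1/2+\Z$. Let $\nu(t)$ be the sum over $i$ of the integers nearest to $t\kappa_i$. Apply $(**)$ to $X:=1/2-t\kappa-\epsilon$, for which $\theta X=1-t\delta_0-2\epsilon$, and let $\epsilon$ decrease to $0$. We obtain
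$$\nu(t)\ge t/2-\{t\}.$$
For $0<t<1$, use this at both $t$ and $-t$. It gives $-t/2\le\nu(t)\le1-t/2$, so $\nu(t)=0$. For $t$ slightly larger than $1/(2a)$, which is less than $1$ by Step 2, we have $\nu(t)=|P^+|-|P^-|$.

\smallskip
{\it Step 4}: Quotients.

Let $K\subset G$ be a nonzero subgroup. The image $\bar\theta$ of $\theta$ in $\Z[G/K]$ is admissible, as one sees by applying $(**)$ to $K$-invariant vectors. By induction, $\bar\theta=[g]+[g']$. The vector $\bar\kappa:=\bar\theta^{-1}\delta_0$ is obtained by summing $\kappa$ over the cosets of $K$.

The equations $\bar\kappa_{i+g}+\bar\kappa_{i+g'}=(\delta_0)_i$ show that $\bar\kappa$ alternates between $1/2$ and $-1/2$ along one coset of $\langle g-g'\rangle$, and vanishes elsewhere. Thus $|\bar\kappa|\le1/2$, and $\bar\kappa\ge0$ only if $g=g'$.

In particular, no nonzero translation preserves $P^-$. Otherwise, taking $K$ to be the stabilizer of $P^-$, we would get an entry $-|K|a<-1/2$ in $\bar\kappa$. So there is at most one $h\in G$ with $P^-+h=P^+$.

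\smallskip
{\it Step 5}: Such an $h$ exists, has order $2$, and satisfies $\kappa_j+\kappa_{j+h}\ge0$ for all $j$.

Put $t:=1/(2a)\in(0,1)$. For $i\in P^-$, take
$$X:=1/2-t\kappa-\delta_i,\qquad U:=t\delta_0.$$
These vectors are nonnegative, and $X$ vanishes exactly on $P^+\cup\{i\}$. Moreover
$$\theta X+U=1-\theta\delta_i,\qquad\Sigma X+\Sigma U=n/2+t/2-1.$$
Let $\beta$ be given by Lemma \ref{boundary}, and put $\mu:=\theta^T\beta$, a nonzero nonnegative vector. From $\mu\cdot X+\beta\cdot U=0$ we see that $\mu$ is supported on $P^+\cup\{i\}$, and that $\beta_0=0$.

For every $g\in G$ we have $\beta_g=\mu\cdot\theta^{-1}\delta_g=\sum_l\mu_l\kappa_{l-g}$. Taking $g=0$ gives $\mu_i=\sum_{l\in P^+}\mu_l$, and we normalize this number to be $1$. Taking $g=i-j$ gives
\begin{equation}\label{convex}
\kappa_j+\sum_{l\in P^+}\mu_l\kappa_{j+l-i}\ge0\qquad(j\in G).
\end{equation}
For $j\in P^-$, this forces $j+l-i\in P^+$ whenever $l\in P^+$ and $\mu_l>0$. By Step 3, $P^-+(l-i)=P^+$ for every such $l$. So $h$ exists, and by its uniqueness $\mu=\delta_i+\delta_{i+h}$. Then \eqref{convex} says that $\kappa_j+\kappa_{j+h}\ge0$.

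Next, for any $i\in P^+$, take
$$X:=1/2+t\kappa-\delta_i,\qquad U:=(1-t)\delta_0.$$
These are nonnegative, $X$ vanishes exactly on $P^-\cup\{i\}$, and
$$\theta X+U=1+\delta_0-\theta\delta_i,\qquad\Sigma X+\Sigma U=n/2-t/2.$$
The same reasoning gives \eqref{convex} with the sum now taken over $l\in P^-$. Putting $j\in P^-$ again, we find $l\in P^-$ with $P^-+(l-i)=P^+$. Hence $i+h=l\in P^-$.

Thus $P^++h=P^-$. Translation by $2h$ therefore preserves $P^-$, so $2h=0$. Clearly $h\ne0$.

\smallskip
{\it Step 6}: The contradiction.

Apply Step 4 to $K:=\{0,h\}$. By Step 5, $\bar\kappa\ge0$, so $\bar\theta=2[g]$ for some $g$. Multiplying $\theta$ by a group element only permutes its rows. We may therefore assume that $\theta$ acts as multiplication by $2$ on $K$-invariant vectors.

Put $y:=\theta\delta_0$. Then $y_j+y_{j+h}$ is $2$ for $j\in K$, and $0$ otherwise. The set
$$J:=\{j:y_j<y_{j+h}\}$$
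is nonempty, because $\theta\delta_0\ne\theta\delta_h$. Since $y$ is integral, $y_j\le0$ on $J$, with equality for at most one $j\in J$.

Let $m$ be the indicator vector of $G\setminus J$. For small $\epsilon>0$, the vector $z:=m-\epsilon y$ is nonnegative. Put
$$w_j:=\min(z_j,z_{j+h}),\qquad X:=w/2+\epsilon\delta_0,\qquad U:=z-w.$$
Then $X,U\ge0$ and $\theta X+U=m$. On each coset of $K$ we have $\max(z_j,z_{j+h})=1-\epsilon\max(y_j,y_{j+h})$. Hence
$$\Sigma X+\Sigma U=\epsilon+\frac n2-\epsilon\sum_{j\in G/K}\max(y_j,y_{j+h})<\frac n2,$$
because the last sum exceeds $\Sigma y/2=1$ when $J$ is nonempty.

The vector $\beta$ given by Lemma \ref{boundary} is supported on $J$, and $\beta\cdot y=(\theta^T\beta)_0\ge0$. So it is supported on $\{j\in J:y_j=0\}$, and hence at a single point. The corresponding row of $\theta$ is nonnegative, which is the desired contradiction.
\end{proof}

We can now show that the digit inequality fails, by a margin proportional to $n$, for all exponents other than the expected ones.

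\begin{thm}\label{gap}
There are absolute constants $p_0$ and $c_0>0$ with the following property. Let $p\ge p_0$ be prime, let $n\ge1$, and put $q=p^n$. Suppose that
$$d\equiv2\bmod(p-1),\qquad\gcd(d,q-1)=2,$$
and that $d$ is not congruent modulo $q-1$ to a sum of two powers of $p$. Then
$$V(d)\le1/2-c_0.$$
In particular, $\ord_qS(a,b)\le1/2-c_0$ for some $a,b\in\F_q^\times$.
\end{thm}
\begin{proof}
If no such constants exist, there is a critical sequence in which no $d$ is congruent to a sum of two powers of $p$. By Theorems \ref{transfer} and \ref{classify}, we may pass to a subsequence along which
$$kd\equiv k(p^a+p^b)\bmod N,$$
with $k$ fixed and $a,b$ depending on the term.

Put $e:=d-p^a-p^b$ and $Z_i:=p^{\bar\imath}e/N$. We have $ke\equiv0$ and $e\not\equiv0$ modulo $N$. So every $Z_i$ lies in $k^{-1}\Z$, and none is an integer. Taking $x=1$ in the definition of $L$ gives
$$\bigl(W\delta_0,\ ([a]+[b])W\delta_0+Z\bigr)\in L.$$
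Since $\|W\delta_0\|\le1/(p-1)$, the point $(0,Z)$ is near $L$.

Change the sign of $Z$ if necessary, so that $\Av\{-Z\}\le1/2$. We also have $\{-Z\}\ge1/k$. For $t:=1/(4k)$, the point $(t,Z+2t)$ is near $L$, and
$$\Phi_t(t,Z+2t)=t+\Av\{-Z\}-2t\le1/2-t.$$
This contradicts $(*)$. The last assertion follows from Lemma \ref{mellin}.
\end{proof}

\begin{thm}\label{main}
There is an absolute constant $p_0$ such that the following holds for every prime $p\ge p_0$ and every $n\ge1$. The monomial $x^d$ is planar over $\F_{p^n}$ if and only if
$$d\equiv p^a+p^b\pmod{p^n-1}$$
for some integers $a,b\ge0$ with $n/\gcd(n,a-b)$ odd.
\end{thm}
\begin{proof}
If $x^d$ is planar, then Lemma \ref{planar} and Theorem \ref{gap} show that $d\equiv p^a+p^b$. Among such exponents, the planar ones are those with $n/\gcd(n,a-b)$ odd, by \cite{Co-Ma}.
\end{proof}

\begin{rmk}
The conjecture predicts that Theorem \ref{main} holds with $p_0=5$. Our passage to subsequences gives no numerical value for $p_0$. Largeness of $p$ is essential to the method, since it is what makes the distances in Lemma \ref{supply} small. We prove nothing about planar polynomials that are not monomials.
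\end{rmk}

\end{document}
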